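\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage{tikz}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ai}{Ai}
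\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[A sharp Gevrey threshold for the Bloch-Torrey operator]{A sharp Gevrey threshold for the low-energy spectrum of the Bloch-Torrey operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the operator $-h^2\Delta+ix_1$ on a bounded domain of dimension at least two, with Dirichlet or Neumann conditions, when $x_1$ has a unique and non-degenerate minimum, equal to $0$. Formal computations place the eigenvalues of size $O(h^{2/3})$ on parallel half-lines, one for each eigenvalue of the complex Airy operator. We prove this prediction when the boundary is of Gevrey order $\sigma<2$. In that case, every Airy-Hermite quasimode of fixed index is also close to a true spectral subspace. The exponent $2$ is sharp: for almost every boundary of Gevrey order $\sigma>2$, the same eigenvalues fill a quadrant of the complex plane, following a Weyl law. The first result rests on a complex scaling along the boundary, and the second on a probabilistic resolvent estimate for variations of the domain.
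\end{abstract}

\maketitle

\section{Motivations and questions}

\subsection{Main motivation}
Let $\Omega\subset\R^{1+n}$, $n\geq1$, be a bounded domain, with points $x=(x_1,x')$. This paper is about the {\em Bloch-Torrey operator}
$$\sB_h:=-h^2\Delta+ix_1$$
on $L^2(\Omega)$, with Dirichlet or Neumann conditions, as $h\to0$. Suppose that the leftmost point of $\overline\Omega$ is the origin, and that the principal curvatures $2\omega_1^2,\dots,2\omega_n^2$ of $\partial\Omega$ at this point are positive. By {\em low-energy spectrum}, we mean the eigenvalues of size $O(h^{2/3})$. A formal separation of variables produces the candidates
\begin{equation}\label{eq:lattice}
\lambda_{m,k}(h):=\mu_mh^{2/3}+e^{i\pi/4}E_kh,\qquad E_k:=\sum_{j=1}^n(2k_j+1)\omega_j,\qquad m\geq1,\ k\in\N^n.
\end{equation}
Here $\mu_m=e^{i\pi/3}|\mu_m|$, and $-|\mu_1|>-|\mu_2|>\dots$ are the zeros of the Airy function $\Ai$ (Dirichlet case) or of $\Ai'$ (Neumann case). Each candidate comes with a quasimode, of width $h^{2/3}$ across the boundary and $h^{1/2}$ along it. For a non-self-adjoint operator, a quasimode does not guarantee a nearby eigenvalue, however accurate it is. This leaves two questions.
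\begin{center}
{\bf Q1:} {\em Is the low-energy spectrum of $\sB_h$ given by \eqref{eq:lattice}?}

\smallskip
{\bf Q2:} {\em Are the true eigenfunctions close to the quasimodes?}
\end{center}
We show that both answers are positive if the boundary is analytic, or of Gevrey order less than $2$. Above the order $2$, and in particular in the class $C^\infty$, the answer to {\bf Q1} is almost surely negative, and we find the law that replaces \eqref{eq:lattice}.

\subsection{Physical background}
In diffusion MRI, the transverse magnetization under a field gradient $g$ evolves by the semigroup of $-\Delta+igx_1$ \cite{Torrey}, so that strong gradients correspond to small $h=g^{-1/2}$. The modes that survive longest are then attached to the boundary. They were computed by Stoller, Happer and Dyson \cite{SHD} in one dimension, and expansions of the form \eqref{eq:lattice} go back to the work of de Swiet and Sen on the disk \cite{dSS}. Numerical results in three dimensions can be found in \cite{Gre}. Impermeable walls are modelled by the Neumann condition, which is why we treat it together with the Dirichlet condition, and in every dimension.

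\subsection{Known results}
Most rigorous results concern the edge of the spectrum. The infimum of its real part was studied by Almog \cite{Alm}, Henry \cite{Hen}, Almog and Henry \cite{AH}, and Almog, Grebenkov and Helffer \cite{AGH}. In particular, \cite{AH} gives an eigenvalue $\lambda_{1,0}(h)+o(h)$ for planar domains. Potentials with interior critical points are treated in \cite{ABM}.

Grebenkov and Helffer \cite{GH} constructed quasimodes for all $(m,k)$ in smooth planar domains, and listed the existence of nearby eigenvalues as an unsolved question. The closest result to ours is due to H\'erau, Krej\v{c}i\v{r}\'ik and Raymond \cite{HKR}. For planar domains with Dirichlet conditions, they proved by a complex scaling in the normal variable that the spectrum within $O(h)$ of $\mu_1h^{2/3}$ consists of simple eigenvalues $\lambda_{1,k}(h)+o(h)$. In the same spectral window, Averseng, Frantz, H\'erau and Raymond \cite{AFHR} established tangential localization at scale $h^{1/2}$ for a model on the half-plane. They ask what happens on an actual domain, and point out that {\bf Q2} is open. Their paper is the starting point of this one. The window of \cite{HKR,AFHR} contains a bounded number of the roughly $h^{-n/3}$ low-energy eigenvalues. We know of no earlier result for $m\geq2$, or for $|k|$ of order $h^{-1/3}$, except when the variables separate.

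In another direction, Hager \cite{Hag}, Hager and Sj\"ostrand \cite{HS} and Sj\"ostrand \cite{Sj} showed that the eigenvalues of many non-self-adjoint semiclassical operators obey a Weyl law after a small, $h$-dependent, random perturbation. An almost sure version for large eigenvalues is proved in \cite{BS}, and the contrast with analytic operators is discussed in \cite{Sj2}. Gevrey regularity is used in \cite{Xio} to obtain spectrum-free regions. In our setting nothing is added to the operator. Only the domain is random, and it is chosen once and for all, independently of $h$.

\subsection{Model operator}\label{sec:model}
Near the origin, write $\Omega=\{x_1>f(x')\}$, where
\begin{equation}\label{eq:Q}
f(x')=Q(x')+O(|x'|^3),\qquad Q(s):=\sum_{j=1}^n\omega_j^2s_j^2,\qquad \omega_j>0.
\end{equation}
Put $\eps=h^{1/3}$, $s=x'/\eps$ and $y=(x_1-f(x'))/\eps^2$. Up to terms of order $\eps$, the operator $h^{-2/3}\sB_h$ becomes
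\begin{equation}\label{eq:model}
\sA-\eps^2\Delta_s+iQ(s)\quad\text{on }\HH:=\R^n_s\times(0,\infty)_y,\qquad \sA:=-\partial_y^2+iy.
\end{equation}
The eigenvalues of $\sA$ are the $\mu_m$, and those of \eqref{eq:model} are
$$z_{m,k}:=h^{-2/3}\lambda_{m,k}=\mu_m+e^{i\pi/4}\eps E_k.$$
By Riemann sums, $\eps^n\sum\delta_{z_{m,k}}$ converges to the measure $\nu_{\rm ray}$ defined by
\begin{equation}\label{eq:ray}
\int\varphi\,d\nu_{\rm ray}:=\frac1{(2\pi)^n}\sum_{m\geq1}\int_{\R^{2n}}\varphi\big(\mu_m+e^{i\pi/4}(|\xi|^2+Q(s))\big)\,ds\,d\xi .
\end{equation}
Counting instead the eigenvalues of the operator-valued symbol of \eqref{eq:model} leads to
\begin{equation}\label{eq:Weyl}
\int\varphi\,d\nu_{\rm Weyl}:=\frac1{(2\pi)^n}\sum_{m\geq1}\int_{\R^{2n}}\varphi\big(\mu_m+|\xi|^2+iQ(s)\big)\,ds\,d\xi .
\end{equation}
These measures are mutually singular (Figure \ref{fig}). The first is carried by half-lines. The second has a density, which is positive on the open quadrant with vertex $\mu_1$. In this quadrant the resolvent of \eqref{eq:model} is exponentially large in $1/\eps$ \cite{Dav,DSZ}, so the discarded terms of order $\eps$ cannot be handled by a Neumann series. All the half-lines with $m\geq2$, including their endpoints, lie inside this quadrant.

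\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=0.55]
\draw (-0.5,0)--(7,0); \draw (0,-0.5)--(0,7);
\draw[dashed] (0,0)--(60:7.6);
\draw[blue,thick] (60:2.338)--++(45:6.9);
\draw[blue,thick] (60:4.088)--++(45:4.75);
\draw[blue,thick] (60:5.521)--++(45:3.0);
\foreach \r/\m in {2.338/1,4.088/2,5.521/3}{\fill (60:\r) circle(3pt); \node[left] at (60:\r) {$\mu_\m$};}
\begin{scope}[xshift=11cm]
\foreach \r in {2.338,4.088,5.521}{\fill[blue,opacity=0.17] (60:\r) rectangle (6.9,6.9);}
\draw (-0.5,0)--(7,0); \draw (0,-0.5)--(0,7);
\draw[dashed] (0,0)--(60:7.6);
\foreach \r/\m in {2.338/1,4.088/2,5.521/3}{\fill (60:\r) circle(3pt); \node[left] at (60:\r) {$\mu_\m$};}
\end{scope}
\end{tikzpicture}
\caption{The supports of $\nu_{\rm ray}$ (left) and of the terms of $\nu_{\rm Weyl}$ (right).}
\label{fig}
\end{figure}

\section{About the main results and their proofs}

\subsection{Statement of the main results}
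Throughout, the boundary condition is either Dirichlet or Neumann, and $\sB_h$ is defined by its form on $H^1_0(\Omega)$ or $H^1(\Omega)$.

\begin{assumption}[Assumptions on $\Omega$]\label{ass}
The set $\Omega\subset\R^{1+n}$ is open, bounded and Lipschitz, and
\begin{itemize}
\item[(i)] the minimum of $x_1$ on $\overline\Omega$ is attained only at the origin;
\item[(ii)] near the origin, $\Omega=\{x_1>f(x')\}$, where $f$ is smooth and $\nabla^2f(0)>0$.
\end{itemize}
\end{assumption}
After a rotation of $x'$, \eqref{eq:Q} holds. We say that $f$ is of {\em Gevrey order} $\sigma\geq1$ if $|\partial^\alpha f|\leq C^{|\alpha|+1}\alpha!^\sigma$ near $0$ for all $\alpha$; the case $\sigma=1$ is analyticity. Eigenvalues are counted with algebraic multiplicity, and we set
$$\nu_h:=h^{n/3}\sum_{\lambda\in\spec(\sB_h)}\delta_{h^{-2/3}\lambda}.$$
Convergence of measures is tested against continuous, compactly supported functions. Let $\mathsf h_j$ be the Hermite functions, and let $\chi$ be a smooth cutoff with small support, equal to $1$ near the origin. The quasimodes and their Gaussian decay rate are
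\begin{align*}
\Psi_{m,k}(x)&:=\chi(x)\,\Ai\Big(e^{i\pi/6}\,\frac{x_1-f(x')}{h^{2/3}}-|\mu_m|\Big)\prod_{j=1}^n\mathsf h_{k_j}\Big(e^{i\pi/8}\sqrt{\frac{\omega_j}h}\,x'_j\Big),\\
\Phi(s)&:=\frac1{2\sqrt2}\sum_{j=1}^n\omega_js_j^2 .
\end{align*}

\begin{theorem}\label{thm:gevrey}
Let $\Omega$ satisfy Assumption \ref{ass}, with $f$ of Gevrey order $\sigma<2$.
\begin{itemize}
\item[(i)] For every $R>0$, there exist $C,h_0>0$ such that, for $h\in(0,h_0)$,
$$\spec(\sB_h)\cap D(0,Rh^{2/3})\subset\bigcup_{m,k}D\big(\lambda_{m,k}(h),\,CE_kh^{4/3}\big).$$
\item[(ii)] Fix $m\geq1$, $k\in\N^n$ and $0<r<\min\{|E_j-E_k|:E_j\neq E_k\}$. For small $h$, the disk $D(\lambda_{m,k}(h),rh)$ contains exactly $\#\{j\in\N^n:E_j=E_k\}$ eigenvalues. For all $\eta\in(0,1)$ and $L>0$, the associated Riesz projection $\sR_{m,k}$ satisfies
\begin{equation}\label{eq:eigenfunction}
\Big\|e^{\min\{(1-\eta)\Phi(x'),\,Lh^{2/3}\}/h}\big(\sR_{m,k}\Psi_{m,k}-\Psi_{m,k}\big)\Big\|=O(h^{1/3})\,\|\Psi_{m,k}\|.
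\end{equation}
\item[(iii)] $\nu_h\to\nu_{\rm ray}$ as $h\to0$.
\end{itemize}
\end{theorem}

For the second result, let $\mathsf g_p,\mathsf g_p'$ ($p\in\Z^n$) be independent standard real Gaussian variables, let $c_p>0$ decay faster than every power of $|p|$, and consider the smooth random function
\begin{equation}\label{eq:w}
w(x'):=\sum_{p\in\Z^n}c_p\big(\mathsf g_p\cos(p\cdot x')+\mathsf g'_p\sin(p\cdot x')\big).
\end{equation}

\begin{theorem}\label{thm:random}
Let $f_0\in C^\infty(\R^n;\R)$, and suppose that $c_p\geq c\,e^{-|p|^{1/\sigma}}$ for some $c>0$ and $\sigma>2$. Then the following holds almost surely. If a domain coincides with $\{x_1>f_0(x')+w(x')\}$ near its leftmost point, and satisfies Assumption \ref{ass} once this point is translated to the origin, then for the translated domain,
$$\nu_h\to\nu_{\rm Weyl}\quad\text{as }h\to0 .$$
\end{theorem}

In both limits, $Q$ is computed from the curvatures of the domain under consideration. The two regimes meet in a single family of examples.

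\begin{corollary}\label{cor}
Let $c_p=c\,e^{-|p|^{1/\sigma}}$, and let $\Omega$ be the deformed ball $\{(x_1+w(x'),x'):|x|<1\}$, translated as above. Almost surely on the event $\sup(|\nabla w|+\|\nabla^2w\|)\leq\frac14$, whose probability tends to $1$ as $c\to0$, the boundary is of Gevrey order $\sigma$ and
$$\lim_{h\to0}\nu_h=\begin{cases}\nu_{\rm ray}&\text{if }1\leq\sigma<2,\\ \nu_{\rm Weyl}&\text{if }\sigma>2.\end{cases}$$
\end{corollary}
\begin{proof}
On this event, $w-\sqrt{1-|x'|^2}$ is uniformly convex and attains its minimum in $|x'|<\frac12$. Almost surely $|\mathsf g_p|+|\mathsf g'_p|=O(1+|p|)$, so $w$ is of Gevrey order $\sigma$. Apply the two theorems.
\end{proof}

\begin{remark}~
\begin{enumerate}[\rm (i)]
\item Theorem \ref{thm:gevrey} covers disks, balls and ellipsoids. If $E_k$ is simple, which is always the case for planar domains, it gives a simple eigenvalue $\lambda_{m,k}+O(h^{4/3})$ with eigenfunction $\sR_{m,k}\Psi_{m,k}$. In general, the functions $\sR_{m,k}\Psi_{m,j}$ with $E_j=E_k$ form a basis of the spectral subspace.
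\item In particular, for every fixed $(m,k)$, the eigenfunctions are localized at the scales $h^{2/3}$ and $h^{1/2}$. The weight $\Phi$ is the quadratic approximation of the Agmon distance of \cite{AFHR}.
\item Since $\nu_{\rm Weyl}$ gives no mass to the half-lines, parts (i) and (iii) of Theorem \ref{thm:gevrey} are false for every $\sigma>2$. They fail for a $C^\infty$-dense set of boundaries, because $f_0$ is arbitrary and $w$ can be arbitrarily small.
\item We make no claim for $\sigma=2$. Also, Theorem \ref{thm:random} describes the bulk of the low-energy spectrum. It does not decide whether one given $\lambda_{m,k}$ with $m\geq2$ remains within $o(h)$ of an eigenvalue.
\end{enumerate}
\end{remark}

\subsection{Sketch of the proofs}
The exponent $2$ comes from a comparison of two exponentials. Low-energy states oscillate along the boundary at frequencies up to $O(h^{-2/3})$. At such frequencies, the Fourier transform of a Gevrey function has size about $\exp(-h^{-2/(3\sigma)})$. The resolvent of the model has size about $\exp(h^{-1/3})$. The product is small precisely when $\sigma<2$.

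For $\sigma<2$, we replace $f$ by its Taylor polynomial of degree $\lfloor1/\eps\rfloor$. This makes it possible to rotate the {\em tangential} variable $s$ by $e^{-i\pi/8}$, which turns $-\eps^2\Delta+iQ$ into a normal operator. Perturbation theory then applies to all the half-lines at once. A differential inequality in the angle shows that undoing the rotation costs at most $e^{C/\eps}$ on the resolvent, and the Taylor remainder is small enough to absorb this loss. The same loss would destroy all information on the eigenfunctions. We recover it from an expansion in complex Hermite functions, whose coefficients decay at every exponential rate.

For $\sigma>2$, the eigenvalues are the zeros of a determinant, whose modulus is a product of singular values. This is the route of \cite{HS,Sj}. Only $O(\eps^{1-n})$ singular values are very small, so the Weyl law follows if the resolvent is $e^{o(1/\eps)}$ at most points. To prove such a bound, we differentiate the logarithm of the determinant twice with respect to the boundary. The operator equals its transpose (a symmetry also essential in \cite{Hag,Sj}), so this derivative is essentially the square of the Green function. A blow-up argument shows that it is large whenever the resolvent is large. On the other hand, the logarithmic derivatives of a holomorphic function are large only on small sets.

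\subsection{Organization of the paper}
Section \ref{sec:reduction} replaces the spectral problem by a finite determinant and proves a comparison principle. Theorem \ref{thm:gevrey} is proved in Section \ref{sec:gevrey}. Section \ref{sec:weyl} deduces Theorem \ref{thm:random} from a resolvent estimate, which is established in Section \ref{sec:random}. The facts needed on Airy and Hermite functions are collected in Appendix \ref{app}.

\subsection{Notation}
We write $\N=\{0,1,\dots\}$, $\eps=h^{1/3}$, and always take $\eps$ small enough. The open disk with center $z$ and radius $r$ is $D(z,r)$, and $|E|$ is the Lebesgue measure of a set $E$. The $L^2$ norm and the operator norm on $L^2$ are denoted by $\|\cdot\|$. Dual spaces and transposes refer to the {\em bilinear} pairing $(u,v)=\int uv$. We put
$$\nabla_\eps:=(\eps\nabla_s,\partial_y),\qquad e(u):=\big(|\nabla_\eps u|^2+(1+|y|+|s|^2)|u|^2\big)^{1/2}.$$
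The form domain of $\sA$ is $\cY$, with $\|v\|_\cY^2=\|v'\|^2+\|(1+y)^{1/2}v\|^2$. The eigenfunction $u_m$ of $\sA$ associated to $\mu_m$ is normalized by $\int u_m^2=1$ (Lemma \ref{lem:airy}). A quantity is {\em negligible} if it is $O(e^{-L/\eps})$ for every $L$. Positive constants $c,C$ never depend on $\eps$.

\section{Reduction to a finite determinant}\label{sec:reduction}

\subsection{Admissible operators}
For an open set $\mathcal O\subset\R^n_s\times\R_y$, let $\cV$ be the space of $u\in H^1_0(\mathcal O)$ (Dirichlet case) or $u\in H^1(\mathcal O)$ (Neumann case) with $\|u\|_\cV:=\|e(u)\|<\infty$. We consider operators $P:\cV\to\cV'$ of the form
\begin{equation}\label{eq:form}
(Pu,v)=\int_{\mathcal O}\partial_yu\,\partial_yv+Zu\cdot Zv+i(y+V)uv,\qquad Z=M\eps\nabla_s-a\,\partial_y+b,
\end{equation}
where the matrix $M$, the vectors $a,b$ and the scalar $V$ are complex measurable functions of $s$. Note that $P^T=P$.

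\begin{definition}[Admissible operator]
Given $C_0\geq2$, the operator $P$ is {\em admissible} if
\begin{itemize}
\item[(i)] $\mathcal O$ coincides with $\HH$ in $\{|s|,|y|<(C_0\eps)^{-1}\}$;
\item[(ii)] $|M|+|a|+|b|\leq C_0$ and $|y+V|\leq C_0(1+|y|+|s|^2)$ on $\mathcal O$;
\item[(iii)] $\Re\big[e^{-i\pi/4}(Pu,\bar u)\big]\geq C_0^{-1}\|u\|_\cV^2-\|u\|^2$ for all $u\in\cV$.
\end{itemize}
Its spectrum is that of the associated closed operator on $L^2(\mathcal O)$.
\end{definition}
Adding uniformly small complex functions to $a$, $b$ and $V$ preserves admissibility, with $2C_0$ in place of $C_0$. In each proof, one value of $C_0$ will serve for all the operators involved.

Choose a radial cutoff $\chi_0\in C_c^\infty(\R^n;[0,1])$, equal to $1$ near $0$, such that $|f-Q|\leq Q/2$ on its support, and put $\tilde f=\chi_0f$. The change of variables $s=x'/\eps$, $y=(x_1-\tilde f(x'))/\eps^2$ has constant Jacobian. It transforms $h^{-2/3}\sB_h$ into an operator $P^\Omega$ of the form \eqref{eq:form}, with
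$$M=1,\qquad b=0,\qquad a=(\nabla\tilde f)(\eps s),\qquad V=\eps^{-2}\tilde f(\eps s).$$
This operator is admissible, because $a$ is real and bounded and, by Assumption \ref{ass}, $x_1$ is comparable to $|x_1-\tilde f(x')|+|x'|^2$ on $\Omega$.

We let $P^f$ be the operator on $\mathcal O=\HH$ with the same $M,a,b$, and with
$$V=\eps^{-2}\tilde f(\eps s)+(1-\chi_0(\eps s))Q(s).$$
Then $Q/2\leq V\leq3Q/2$, so $P^f$ is admissible too. For every $L$, its coefficients satisfy
\begin{equation}\label{eq:local}
|a|+|V-Q|\leq C_L\eps\quad\text{on }\{|s|\leq L\}.
\end{equation}

\subsection{The matrix \texorpdfstring{$F(z)$}{F(z)} and its properties}
Fix $R\geq2$. Let $\Lambda=\sqrt2(1+2R)$, and let $\ell\geq2C_0(1+2R)$ be so large that
\begin{equation}\label{eq:B}
B:=(-\ell,\ell)^n\times\{|\xi|<\ell\}\quad\text{contains}\quad\{(s,\xi):Q(s)\leq R,\ |\xi|^2\leq R\}.
\end{equation}
Let $\Pi_s$ be the spectral projection on $[0,\ell^2]$ of the Neumann realization of $-\eps^2\Delta_s$ on $(-\ell,\ell)^n$. Let $\Pi_y$ be the same projection for the Neumann realization of $-\partial_y^2$ on $(0,\ell)$. Extending functions by zero, we obtain a real orthogonal projection $\Pi=\Pi_s\otimes\Pi_y$ on $L^2(\mathcal O)$, whose range does not depend on $P$. A lattice point count gives $\rank\Pi_s\sim(2\pi\eps)^{-n}|B|$, so $\rank\Pi=O(\eps^{-n})$.

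For $P$ admissible and $|z|<2R$, we define
\begin{align*}
\tG(z)&:=(P+\Lambda\Pi-z)^{-1},& F(z)&:=\big(1-\Lambda\Pi\tG(z)\Pi\big)\big|_{\Ran\Pi},\\
\cU(z)&:=\eps^n\log|\det F(z)|,&\cN(z)&:=\|(P-z)^{-1}\|_{\cV'\to\cV}\in(0,\infty].
\end{align*}

\begin{proposition}[Elementary properties of $F$]\label{prop:F}~
\begin{itemize}
\item[(i)] $\tG(z):\cV'\to\cV$ is holomorphic on $D(0,2R)$, with norm at most $2C_0$.
\item[(ii)] $P-z$ is invertible if and only if $F(z)$ is. In that case $G:=(P-z)^{-1}$ satisfies
\begin{equation}\label{eq:K}
G=\tG+K,\qquad K:=\Lambda\tG\Pi F^{-1}\Pi\tG,\qquad F^{-1}=1+\Lambda\Pi G\Pi,
\end{equation}
and $\cN$ is comparable to each of $1+\|G\|$, $1+\|K\|$ and $1+\|F^{-1}\|$.
\item[(iii)] In $D(0,2R)$, one has $\frac1{2\pi}\Delta\cU=\eps^n\sum_{z\in\spec P}\delta_z$.
\item[(iv)] As $\eps$ and $P$ vary, the functions $\cU$ are uniformly bounded above and form a relatively compact subset of $L^1(D(0,R))$.
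\end{itemize}
\end{proposition}
\begin{proof}
Using the gradient inside the box $(-\ell,\ell)^n\times(0,\ell)$ and the weight $|y|+|s|^2$ outside, we get $\|(1-\Pi)u\|^2\leq\ell^{-1}\|u\|^2_\cV$. Hence
\begin{equation}\label{eq:coercive}
\Re\big[e^{-i\pi/4}((P+\Lambda\Pi-z)u,\bar u)\big]\geq C_0^{-1}\|u\|_\cV^2-(1+2R)\|(1-\Pi)u\|^2\geq\frac{\|u\|_\cV^2}{2C_0},
\end{equation}
and (i) follows from the Lax-Milgram theorem.

The factorization $P-z=\tG^{-1}(1-\Lambda\tG\Pi)$ gives \eqref{eq:K}. The comparisons follow, since $\cN\geq c$ by the boundedness of $P-z:\cV\to\cV'$. By the Weinstein-Aronszajn formula \cite[Chapter IV, \S6]{Kato}, the order of a zero of $\det F$ is the algebraic multiplicity of the corresponding eigenvalue of $P$. This is (iii).

Finally, $\|F\|\leq C$, so $\cU\leq C$. At $z_0=-e^{i\pi/4}$, admissibility gives $\cN\leq C_0$, so $\cU(z_0)\geq-C$. A family of subharmonic functions on a disk which is bounded above, and bounded below at one point, is relatively compact in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}.
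\end{proof}

\subsection{Comparison of two admissible operators}
Let
$$\varrho_0(s,y):=\max\big\{0,\ (|s|_\infty-\ell)/\eps,\ |y|-\ell\big\}.$$
We say that two admissible operators are {\em $\eta$-close} if there is $T\geq1$ with $e^{-c_0T}\leq\eta$ such that, on $\{\varrho_0<T+2\}$, their open sets coincide and their coefficients differ by at most $\eta$. Here $c_0$ is the constant $c$ of Lemma \ref{lem:agmon} below for $C_1=2C_0$. For example,
\begin{equation}\label{eq:close}
P^\Omega\text{ and }P^f\text{ are $e^{-c/\eps^2}$-close.}
\end{equation}
Bounded operators on $L^2(\mathcal O)$ are regarded as operators on $L^2(\R^{n+1})$, by restriction and extension by zero.

\begin{proposition}[Comparison principle]\label{prop:compare}
If $P_1$ and $P_2$ are $\eta$-close, $|z|<2R$ and $\eta\,\cN_1(z)$ is small enough, then at the point $z$,
$$\cN_2\leq C\cN_1,\qquad|\cU_1-\cU_2|\leq C\eta\,\cN_1,\qquad\|K_1-K_2\|\leq C\eta\,\cN_1^2 .$$
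Consequently, if $\eta\,\cN_1^2$ is small on a circle in $D(0,2R)$, the two associated Riesz projections differ by $O(\eta\sup\cN_1^2)$ and have the same rank.
\end{proposition}

The proof uses the following estimate of Agmon type.

\begin{lemma}\label{lem:agmon}
Let $P$ be admissible, $|z|<2R$, and let $\varrho\geq0$ be Lipschitz with $|\nabla_\eps\varrho|\leq1$. Suppose that $\|v\|_\cV\leq C_1\|(P-z)v\|_{\cV'}$ for all $v\in\cV$ vanishing on $\{\varrho=0\}$. Then there are $c,C>0$, depending only on $C_0$ and $C_1$, such that for $u\in\cV$ and $T\geq1$,
$$\|e(u)\|_{L^2(\varrho\geq T)}\leq C\|(P-z)u\|_{\cV'}+Ce^{-cT}\|u\|_\cV.$$
The first term on the right can be omitted if $(P-z)u$ is an $L^2$ function supported in $\{\varrho=0\}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:compare} using Lemma \ref{lem:agmon}]
If $v$ vanishes on $\{\varrho_0=0\}$, then $\Pi v=0$. By \eqref{eq:coercive}, the lemma thus applies with $\varrho=\varrho_0$. Let $\psi\in\Ran\Pi$ have norm $1$ and put $u=\tG_1\psi$. Since $(P_1-z)u\in\Ran\Pi$, we get $\|e(u)\|_{L^2(\varrho_0\geq T)}\leq C\eta$. The cutoff $\theta=\min\{1,(T+1-\varrho_0)_+\}$ satisfies $\theta\Pi=\Pi\theta=\Pi$, so
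$$(P_2+\Lambda\Pi-z)\theta u=\psi+[P_1,\theta]u+(P_2-P_1)\theta u=\psi+O(\eta)\quad\text{in }\cV_2'.$$
Hence $\|\tG_1\Pi-\tG_2\Pi\|\leq C\eta$ and, by transposition, $\|\Pi\tG_1-\Pi\tG_2\|\leq C\eta$. In particular $F_1^{-1}F_2=1+O(\eta\,\cN_1)$. The three estimates follow from \eqref{eq:K} and $\rank\Pi=O(\eps^{-n})$. As $\tG_j$ is holomorphic, the Riesz projections are $-\frac1{2\pi i}\oint K_j\,dz$. Two projections at distance less than $1$ have the same rank.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:agmon}]
Let $\theta=e^{-cT}(e^{c\min(\varrho,T)}-1)$, so that $|\nabla_\eps\theta|\leq c(\theta+e^{-cT})\leq c$. By \eqref{eq:form}, $\|[P,\theta]u\|_{\cV'}\leq C\||\nabla_\eps\theta|e(u)\|$. The hypothesis, applied to $\theta u$, gives
$$\|\theta e(u)\|\leq C_1\|\theta(P-z)u\|_{\cV'}+Cc\,\|\theta e(u)\|+Cc\,e^{-cT}\|u\|_\cV.$$
We choose $c$ with $Cc\leq\frac12$, and note that $\theta\geq1-e^{-c}$ on $\{\varrho\geq T\}$.
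\end{proof}

\section{Boundaries of Gevrey order less than two}\label{sec:gevrey}

\subsection{The two key estimates}
In this section, $f$ is of Gevrey order $\sigma<2$. Given $C_2>0$, we put
$$\Sigma:=D(0,2R)\setminus\bigcup_{m,k}D(z_{m,k},C_2\eps^2E_k).$$
When $m,k,r$ are fixed as in Theorem \ref{thm:gevrey} (ii), we take $R>|\mu_m|$ and let $\sC$ be the positively oriented circle $|z-z_{m,k}|=r\eps$. The eigenfunctions of $-\eps^2\Delta+iQ$ are
$$\phi_k(s):=\prod_{j=1}^n(\omega_j/\eps)^{1/4}\,\mathsf h_{k_j}\big(e^{i\pi/8}\sqrt{\omega_j/\eps}\,s_j\big),$$
with eigenvalues $e^{i\pi/4}\eps E_k$.

\begin{proposition}[Eigenvalues and resolvent]\label{prop:spectrum}
There exist $C_2,C>0$ such that $P^\Omega$ and $P^f$ have the following properties.
\begin{itemize}
\item[(i)] $\cN(z)\leq e^{C/\eps}$ for all $z\in\Sigma$.
\item[(ii)] $\sC\subset\Sigma$, and $\sC$ encloses exactly $\#\{j:E_j=E_k\}$ eigenvalues.
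\item[(iii)] $\frac1{2\pi}\Delta\cU\to\nu_{\rm ray}$ in $D(0,R)$.
\end{itemize}
\end{proposition}

\begin{proposition}[Resolvent applied to a quasimode]\label{prop:hermite}
Let $\psi=\phi_k(s)u_m(y)$, $\eta\in(0,1)$ and $L_1>0$. There is a continuous map $v:\sC\to\cV$ such that
$$\sup_{z\in\sC}\|(P^f-z)v(z)-\psi\|_{\cV'}\leq e^{-L_1/\eps},\qquad\Big\|e^{(1-\eta)\Phi/\eps}\Big(\psi+\frac1{2\pi i}\oint_\sC v(z)\,dz\Big)\Big\|\leq C\eps .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:gevrey} using Propositions \ref{prop:spectrum} and \ref{prop:hermite}]
Since $R$ is arbitrary, everything except \eqref{eq:eigenfunction} is contained in Proposition \ref{prop:spectrum}. In the variables $(s,y)$, the weight in \eqref{eq:eigenfunction} is $e^{\min\{(1-\eta)\Phi(s),L\}/\eps}$. After normalization, $\Psi_{m,k}$ differs from $\psi$ by a negligible term, and $\|\psi\|$ does not depend on $\eps$.

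By \eqref{eq:close} and Proposition \ref{prop:compare}, the Riesz projections of $P^\Omega$ and $P^f$ differ by a negligible operator. Their norms are at most $e^{C/\eps}$. Moreover, $(P^f-z)^{-1}\psi=v(z)+O(e^{(C-L_1)/\eps})$ on $\sC$. Therefore
$$\sR_{m,k}\Psi_{m,k}-\Psi_{m,k}=-\Big(\psi+\frac1{2\pi i}\oint_\sC v(z)\,dz\Big)+O(e^{(C-L_1)/\eps})\quad\text{in }L^2,$$
and it suffices to take $L_1=C+L+1$.
\end{proof}

The Gevrey hypothesis enters only through the next lemma. Let $N=\lfloor1/\eps\rfloor$, and let
$$V^\sharp(s)=Q(s)+\sum_{3\leq|\alpha|\leq N}V_\alpha s^\alpha$$
be the Taylor polynomial of degree $N$ of $\eps^{-2}f(\eps s)$.

\begin{lemma}\label{lem:taylor}
For every $L\geq1$, one has $\sum_{3\leq|\alpha|\leq N}|V_\alpha|L^{|\alpha|}\leq C_L\eps$, and $\eps^{-2}f(\eps s)-V^\sharp(s)$ is negligible in $C^1(\{|s|\leq L\})$.
\end{lemma}
\begin{proof}
The terms of degree $j$ contribute at most $\eps^{-2}(CL\eps)^jj!^{\sigma-1}$. For $j\leq N$, the ratio of two consecutive bounds is at most $CL\eps^{2-\sigma}\leq\frac12$, so the sum is controlled by the term $j=3$. By Taylor's formula, the remainder and its gradient are at most $\eps^{-2}(CL\eps^{2-\sigma})^N$, which is negligible.
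\end{proof}

\subsection{Perturbations of the separated operator}
Let $I\subset\N^n$ and $\beta_j=\eps E_j$. On sequences $v=(v_j)_{j\in I}$ of elements of $\cY$, consider
$$(P^{\rm sep}v)_j:=(\sA+e^{i\pi/4}\beta_j)v_j,\qquad[v]^2:=\sum_{j\in I}\min(\beta_j,1)\big(\|v_j\|_\cY^2+\beta_j\|v_j\|^2\big).$$

\begin{lemma}\label{lem:sep}
Let $S$ be an operator with $|(Sv,v')|\leq C_1\eps[v][v']$. If $C_2$ is large enough, depending on $C_1$ and $R$ but not on $I$, the following holds.
\begin{itemize}
\item[(i)] For $z\in\Sigma$, $(P^{\rm sep}+S-z)^{-1}$ exists and is $O(\eps^{-2})$ from $\ell^2(I;L^2)$ to $\ell^2(I;\cY)$.
\item[(ii)] $\sC\subset\Sigma$, and the Riesz projections of $P^{\rm sep}+S$ and $P^{\rm sep}$ for $\sC$ differ by $O(\eps)$ on $\ell^2(I;L^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:airy} (ii), the norm of $(P^{\rm sep}-z)^{-1}$, from the dual norm of $[\,\cdot\,]$ to $[\,\cdot\,]$, is at most
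\begin{equation}\label{eq:sep}
C+C\sup_{m',j}\frac{\min(\beta_j,1)}{|z-z_{m',j}|}.
\end{equation}
On $\Sigma$, this is at most $C+C/(C_2\eps)$, which is less than $1/(2C_1\eps)$ if $C_2$ is large. The Neumann series converges, and the inverse is $O(\eps^{-1})$ in these norms. Since $\|v\|_{\ell^2(I;\cY)}\leq C\eps^{-1/2}[v]$, we obtain (i).

Let $z\in\sC$. By the choice of $r$, $|z-z_{m,j}|\geq c\beta_j$ for all $j$. For $m'\neq m$, the difference $\mu_m-\mu_{m'}$ is a non-zero real multiple of $e^{i\pi/3}$, which is not parallel to $e^{i\pi/4}$. Hence $|z-z_{m',j}|\geq c(1+\beta_j)$. Thus $\sC\subset\Sigma$, and \eqref{eq:sep} is bounded on $\sC$. The two resolvents then differ by $O(\eps)$ in the norms above, hence by $O(1)$ on $\ell^2(I;L^2)$. The length of $\sC$ is $O(\eps)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spectrum}}
We use a complex scaling that is switched off at large distance, as in Hunziker \cite{Hun}.
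\begin{enumerate}[1.]
\item {\em The scaled operators.} Let $L=\sqrt n(\ell+2)$. Choose a radial $\vartheta\in C_c^\infty(\R^n;[0,1])$, equal to $1$ on $\{|s|\leq L\}$, such that $|s||\nabla\vartheta|$ is less than a small absolute constant. A slowly varying function of $\log|s|$ will do. Say that $\supp\vartheta\subset\{|s|\leq L'\}$. Let $P^\sharp$ be obtained from $P^f$ by replacing $(a,V)$ with $(\eps\nabla V^\sharp,V^\sharp)$ on $\{|s|\leq2L'\}$. By Lemma \ref{lem:taylor} and \eqref{eq:close}, $P^\sharp$ is $\eta$-close to both $P^f$ and $P^\Omega$, with $\eta$ negligible.

Put $\kappa_\tau(s)=e^{\tau\vartheta(s)}s$ and $J_\tau=\det\kappa_\tau'$. For small real $\tau$, the map $U_\tau u=J_\tau^{1/2}\,u(\kappa_\tau(s),y)$ is unitary. The operator $P^\sharp_\tau=U_\tau P^\sharp U_\tau^{-1}$ has the form \eqref{eq:form}. Its coefficients are unchanged outside $\supp\vartheta$, and on $\supp\vartheta$ they are
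$$M=(\kappa_\tau')^{-T},\qquad b=-\frac{\eps M\nabla J_\tau}{2J_\tau},\qquad a=\eps(\nabla V^\sharp)\circ\kappa_\tau,\qquad V=V^\sharp\circ\kappa_\tau .$$
As $V^\sharp$ is a polynomial, these formulas are holomorphic in $\tau$. They define $P^\sharp_\tau$ on a small convex neighborhood $\mathcal T$ of the segment from $0$ to $\tau_1:=-i\pi/8$.

On $\supp\vartheta$, we have $a,b=O(\eps)$ and $V=e^{2\tau\vartheta}Q+O(\eps)$ by Lemma \ref{lem:taylor}, while $M^TM=e^{-2\tau\vartheta}(1+O(|s||\nabla\vartheta|))$. For $\tau\in\mathcal T$, both $e^{-i\pi/4-2\tau\vartheta}$ and $e^{i\pi/4+2\tau\vartheta}$ have real part at least $\frac12$. The integrand of \eqref{eq:form} is therefore pointwise coercive, and $P_\tau^\sharp$ is admissible for small $\eps$. The constant $C_0$ does not depend on $L$ or $L'$, so the choice of $\ell$ is not circular.

\item {\em The operator at $\tau=\tau_1$.} On $\{|s|\leq L\}$, the coefficients of $P^\sharp_{\tau_1}$ satisfy
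$$M=e^{i\pi/8},\qquad b=0,\qquad|a|\leq C\eps|s|,\qquad|V-e^{-i\pi/4}Q|\leq C\eps|s|^2 .$$
Let $P^{\rm loc}$ have these coefficients on $\{|s|\leq L\}$, and $(M,b,a,V)=(e^{i\pi/8},0,0,e^{-i\pi/4}Q)$ elsewhere. In the orthonormal eigenbasis of the self-adjoint operator $-\eps^2\Delta+Q$, the admissible operator $\sA+e^{i\pi/4}(-\eps^2\Delta+Q)$ is $P^{\rm sep}$, with $I=\N^n$. Moreover,
$$\|\eps\nabla_sv\|+\||s|v\|+\|\min(|s|,1)\,\partial_yv\|\leq C[v].$$
For the last term, use the bound $|s|$ on the modes with $\beta_j\leq1$ and the bound $1$ on the others. So Lemma \ref{lem:sep} applies to $S=P^{\rm loc}-P^{\rm sep}$. The operators $P^{\rm loc}$ and $P^\sharp_{\tau_1}$ are $e^{-c/\eps}$-close. By Proposition \ref{prop:compare}, $P^\sharp_{\tau_1}$ satisfies $\cN=O(\eps^{-2})$ on $\Sigma$, as well as (ii).

\item {\em Undoing the scaling.} Let $G_\tau=(P_\tau^\sharp-z)^{-1}$. For real $\tau$, one has $\partial_\tau U_\tau=\Xi_\tau U_\tau$, where
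$$\Xi_\tau=\mathsf v_\tau\cdot\nabla_s+\tfrac12\operatorname{div}\mathsf v_\tau=-\Xi_\tau^T,\qquad\mathsf v_\tau=\frac{\vartheta(s)\,s}{1+\tau s\cdot\nabla\vartheta(s)} .$$
Hence, for $u,v\in C_c^\infty(\HH)$, small real $\tau$, and $z$ near $-e^{i\pi/4}$,
\begin{equation}\label{eq:dtau}
\partial_\tau(G_\tau u,v)=(\Xi_\tau G_\tau u,v)+(u,\Xi_\tau G_\tau v).
\end{equation}
Both sides are holomorphic in $(\tau,z)\in\mathcal T\times D(0,2R)$ outside the zero set of $\det F_\tau(z)$. The complement of this zero set is connected, so \eqref{eq:dtau} holds on all of it. Since $\Xi_\tau:\cV\to L^2$ has norm $O(1/\eps)$, Proposition \ref{prop:F} (ii) yields
$$\|\partial_\tau G_\tau\|\leq C\eps^{-1}(1+\|G_\tau\|).$$
By Gr\"onwall's lemma, for fixed $z$, the set of $\tau\in[0,\tau_1]$ at which $G_\tau$ exists is both open and closed, and $1+\|G_0\|\leq e^{C/\eps}(1+\|G_{\tau_1}\|)$. So the spectrum in $D(0,2R)$ is constant along the segment. The multiplicities are constant as well, by continuity of the Riesz projections. Thus $P^\sharp$ satisfies (i) and (ii). By Proposition \ref{prop:compare}, so do $P^f$ and $P^\Omega$.

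\item {\em The limit measure.} Fix $z\in D(0,R)$ outside the half-lines $\mu_m+e^{i\pi/4}[0,\infty)$. At $z$, the resolvent of $P^{\rm sep}$ is bounded uniformly in $\eps$, and $P^{\rm sep}$ is $O(\eps)$-close to $P^\sharp_{\tau_1}$. The difference of their functions $\cU$ therefore tends to $0$ at $z$. The same is true for the pairs $(P^\sharp,P^f)$ and $(P^\sharp,P^\Omega)$, since $z\in\Sigma$ for small $\eps$. By Proposition \ref{prop:F} (iv), these differences tend to $0$ in $L^1(D(0,R))$. We take Laplacians, and recall that $P^\sharp$ and $P^\sharp_{\tau_1}$ have the same eigenvalues in $D(0,R)$, while those of $P^{\rm sep}$ are the $z_{m,k}$. This proves (iii).\qed
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:hermite}}
\begin{enumerate}[1.]
\item Let $\mathcal P$ be given by \eqref{eq:form} with $M=1$, $b=0$, $a=\eps\nabla V^\sharp$ and $V=V^\sharp$ on all of $\HH$. We only let it act on finite sums $\sum_j\phi_j(s)v_j(y)$ with $v_j\in\cY$, which it maps to finite sums with coefficients in $\cY'$. On the coefficients, $\mathcal P=P^{\rm sep}+S$, where
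$$S=\sum_{l=1}^n\big(\eps\partial_{s_l}\circ a_l\big)\otimes\partial_y-(a\cdot\eps\nabla_s)\otimes\partial_y^T+(a\cdot a)\otimes\partial_y^T\partial_y+i(V^\sharp-Q)\otimes1 .$$
The second factors are bounded from $\cY$ to $\cY'$. The first factors are linear combinations of words in the letters $s_l$ and $\eps\partial_{s_l}$, of length $d\in[2,2N]$. By Lemma \ref{lem:taylor}, for every $L$, the moduli of their coefficients, multiplied by $L^d$, have a sum at most $C_L\eps$.

\item Fix $\Theta\geq1$, and use $\Theta^{|j|}v_j$ as coordinates. By Lemma \ref{lem:hermite}, each letter is a sum of two shifts of the index $j$. Starting from $|j|\leq N$, a word only visits indices of length at most $3N$, for which $\beta_j\leq C$. So a word of length $d$ is a sum of $2^d$ shifts $j\mapsto j'$, with coefficients bounded by $(C\Theta)^d(\beta_j\beta_{j'})^{1/2}$. The two square roots come from the first and last letters. By the Cauchy-Schwarz inequality, in these coordinates,
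\begin{equation}\label{eq:S}
|(Sv,v')|\leq C_\Theta\,\eps\,[v][v']\qquad\text{whenever $v$ is supported in }I:=\{|j|\leq N\}.
\end{equation}

\item Let $\mathcal P_I$ be the truncation of $\mathcal P$ to $I$. By \eqref{eq:S} and Lemma \ref{lem:sep}, $\tilde v(z):=(\mathcal P_I-z)^{-1}\psi$ exists on $\sC$. The Riesz projection of $P^{\rm sep}$ fixes $\psi$. Writing $\rho:=\psi+\frac1{2\pi i}\oint_\sC\tilde v\,dz$, we thus obtain
$$\|\tilde v_j(z)\|_\cY\leq C_\Theta\,\eps^{-2}\,\Theta^{-|j|},\qquad\|\rho_j\|\leq C_\Theta\,\eps\,\Theta^{-|j|}.$$
By \eqref{eq:S} again, $(\mathcal P-z)\tilde v-\psi=\sum_{N<|j|\leq3N}\phi_j\,r_j$ with $\|r_j\|_{\cY'}\leq C_\Theta\,\eps^{-1}\Theta^{-|j|}$.

\item By Lemma \ref{lem:hermite}, the weighted norms of the $\phi_j$ grow at most like $C_\eta^{|j|}$. For $\Theta$ large enough, summing the series gives
\begin{gather*}
\|e^{(1-\eta)\Phi/\eps}\rho\|\leq C\eps,\qquad\|e^{\Phi/(2\eps)}e(\tilde v)\|\leq C\eps^{-2},\\
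\|(\mathcal P-z)\tilde v-\psi\|_{\cV'}\leq e^{-(L_1+1)/\eps}.
\end{gather*}
Put $v=\theta(s)\tilde v$, where $\theta\in C_c^\infty(\R^n;[0,1])$ equals $1$ on $\{\Phi\leq2L_1+2\}$. Then
$$(P^f-z)v-\psi=\theta\big((\mathcal P-z)\tilde v-\psi\big)+[\mathcal P,\theta]\tilde v+(P^f-\mathcal P)v-(1-\theta)\psi .$$
The third term is negligible by Lemma \ref{lem:taylor}, and the others are $O(\eps^{-2}e^{-(L_1+1)/\eps})$. This is the first estimate. The second follows from $\psi+\frac1{2\pi i}\oint v\,dz=\theta\rho+(1-\theta)\psi$.\qed
\end{enumerate}

\section{Sharpness of Theorem \ref{thm:gevrey}: the Weyl law}\label{sec:weyl}

From now on, $f$ is not assumed to be Gevrey, and $Q$ need not be diagonal.

\subsection{Reduction to a resolvent estimate}
For $\rho=(s,\xi)\in\R^{2n}$, put $q(\rho)=|\xi|^2+iQ(s)$. As in \eqref{eq:coercive}, the matrix
$$F_0(\zeta):=\big(1-\Lambda\Pi_y(\sA+\Lambda\Pi_y-\zeta)^{-1}\Pi_y\big)\big|_{\Ran\Pi_y}$$
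is holomorphic on $\{\Re(e^{-i\pi/4}\zeta)<2R\}$. In this half-plane, the zeros of its determinant are the $\mu_m$, and they are simple. By \eqref{eq:B}, the function
$$\cU_{\rm Weyl}(z):=\frac1{(2\pi)^n}\int_B\log|\det F_0(z-q(\rho))|\,d\rho$$
satisfies $\frac1{2\pi}\Delta\cU_{\rm Weyl}=\nu_{\rm Weyl}$ in $D(0,R)$.

\begin{proposition}[Asymptotics of the determinant]\label{prop:det}
Fix $z\in D(0,R)$ with $\Re z\neq\Re\mu_m$ and $\Im z\neq\Im\mu_m$ for all $m$. For the operator $P^f$, as $\eps\to0$,
$$|\cU(z)-\cU_{\rm Weyl}(z)|\leq o(1)+C_z\,\eps\log(2+\cN(z)).$$
\end{proposition}

In the setting of Theorem \ref{thm:random}, we fix $\gamma\in(2/\sigma,1)$ and put
$$\delta=\delta(\eps):=\exp(-\eps^{-\gamma}),\qquad f_{w,x_*}:=(f_0+w)(x_*+\cdot)-(f_0+w)(x_*).$$

\begin{proposition}[Main resolvent estimate]\label{prop:resolvent}
Almost surely, the following holds for every non-degenerate local minimum $x_*$ of $f_0+w$. For $f=f_{w,x_*}$ and a suitable cutoff $\chi_0$, the operator $P^f$ satisfies, for every $R$,
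$$\big|\{z\in D(0,R):\cN(z)>2\delta^{-2}\}\big|\to0\quad\text{as }\eps\to0.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:random} using Propositions \ref{prop:det} and \ref{prop:resolvent}]
Where $\cN\leq2\delta^{-2}$, we have $\eps\log(2+\cN)=O(\eps^{1-\gamma})$. So the function $\cU$ of $P^f$ tends to $\cU_{\rm Weyl}$ in measure on $D(0,R)$. By \eqref{eq:close} and Proposition \ref{prop:compare}, so does that of $P^\Omega$. By Proposition \ref{prop:F} (iv), the convergence holds in $L^1$. It remains to take Laplacians, $R$ being arbitrary.
\end{proof}

\subsection{Proof of Proposition \ref{prop:det}}
Write $P=P^f$. For $g\in C_c^\infty(\R^n)$ and $\rho=(s_0,\xi)$, put
$$g_\rho(s)=\eps^{-n/4}g\Big(\frac{s-s_0}{\sqrt\eps}\Big)e^{i\xi\cdot s/\eps},\qquad T_gu(\rho)=(2\pi\eps)^{-n/2}\int u(s,\cdot)g_\rho(s)\,ds .$$
By Plancherel's theorem, $\|T_gu\|=\|g\|\|u\|$. We fix a real $g$ with $\|g\|=1$ and write $T=T_g$. Denoting by $X$ the variable of $g$, we have
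\begin{equation}\label{eq:coherent}
(-\eps^2\Delta+iQ-q(\rho))g_\rho=\sqrt\eps\,\big(i\nabla Q(s_0)\cdot Xg-2i\xi\cdot\nabla g\big)_\rho+\eps\,(iQg-\Delta g)_\rho .
\end{equation}
\begin{enumerate}[1.]
\item {\em Distribution of the singular values.} We claim that for every continuous $\varphi$,
\begin{equation}\label{eq:szego}
(2\pi\eps)^n\tr\varphi(F^*F)\to\int_B\tr\varphi\big(F_0^*F_0(z-q(\rho))\big)\,d\rho .
\end{equation}
Fix $\rho\in B$. The function $g_\rho$ is supported inside $(-\ell,\ell)^n$ and $(-\eps^2\Delta-|\xi|^2)g_\rho=O(\sqrt\eps)$, so $\Pi_sg_\rho=g_\rho+o(1)$. Let $\psi\in\Ran\Pi_y$ and $v=(\sA+\Lambda\Pi_y+q(\rho)-z)^{-1}\psi$. By \eqref{eq:local} and \eqref{eq:coherent}, $(P+\Lambda\Pi-z)(g_\rho v)=g_\rho\psi+o(1)$ in $\cV'$. Thus
$$F\,\Pi(g_\rho\psi)=\Pi\big(g_\rho\,F_0(z-q(\rho))\psi\big)+o(1).$$
The same holds for the adjoints. Indeed $F$ and $F_0$ are symmetric, $\overline{g_\rho}=g_{(s_0,-\xi)}$, and $q$ is even in $\xi$. By polynomial approximation, it also holds for $\varphi(F^*F)$ and $\varphi(F_0^*F_0)$. Now, with $\psi$ running over an orthonormal basis of $\Ran\Pi_y$,
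$$(2\pi\eps)^n\tr\varphi(F^*F)=\sum_\psi\int_{\R^{2n}}\big\langle\varphi(F^*F)\Pi(g_\rho\psi),\Pi(g_\rho\psi)\big\rangle_{L^2}\,d\rho .$$
Dominated convergence applies on $B$. The rest of the integral tends to $0$, because
$$\int_{\R^{2n}\setminus B}\|\Pi_sg_\rho\|^2d\rho=(2\pi\eps)^n\rank\Pi_s-\int_B\|\Pi_sg_\rho\|^2d\rho\to|B|-|B| .$$

\item {\em Small singular values.} Let $\mathsf n(t)$ be the number of singular values of $F(z)$ in $[0,t]$. We claim that
\begin{equation}\label{eq:count}
\mathsf n(t)\leq C_z\,\eps^{-n}(t^2+\eps),\qquad0<t\leq\tfrac12 .
\end{equation}
If $\|Fv\|\leq t\|v\|$, then $u=\tG v$ satisfies $(P-z)u=Fv$ and $\Lambda\Pi u=v-Fv$. So there is a space $E$ of dimension $\mathsf n(t)$ on which $\|(P-z)u\|\leq Ct\|u\|$ and $\|u\|_\cV\leq C\|u\|$.

The identities $s_0g_\rho=sg_\rho-\sqrt\eps(Xg)_\rho$ and $\xi g_\rho=-i\eps\nabla g_\rho+i\sqrt\eps(\nabla g)_\rho$ give
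$$\int\big(|\rho|^2\|Tu(\rho)\|^2+\|Tu(\rho)\|_\cY^2\big)\,d\rho\leq C\|u\|_\cV^2 .$$
The embedding $\cY\subset L^2$ is compact. Hence there are a ball $B'\subset\R^{2n}$ and a finite rank orthogonal projection $\Pi'$ on $L^2(0,\infty)$, independent of $\eps$ and $t$, such that $\int_{B'}\|\Pi'Tu\|^2\geq\frac34\|u\|^2$ for $u\in E$.

The transpose of $T$ maps $L^2(B';\cY)$ boundedly into functions of $\cV$ with $s$-support in a fixed ball. Testing $(P-z)u$ against such functions, and using \eqref{eq:local} and \eqref{eq:coherent}, we find
$$\|(\sA+q-z)Tu\|_{L^2(B';\cY')}\leq C(t+\sqrt\eps)\|u\|,\qquad u\in E.$$
With $\mathsf d(\rho)=\dist(z-q(\rho),\spec\sA)$, Lemma \ref{lem:airy} (ii) gives $\int_{B'}\mathsf d^2\|Tu\|^2\leq C(t^2+\eps)\|u\|^2$. So if $B''=\{\rho\in B':\mathsf d^2\leq4C(t^2+\eps)\}$, then $\int_{B''}\|\Pi'Tu\|^2\geq\frac12\|u\|^2$. Summing over an orthonormal basis of $E$ and using Bessel's inequality, we obtain
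$$\tfrac12\mathsf n(t)\leq(2\pi\eps)^{-n}|B''|\rank\Pi'.$$
By the assumption on $z$, each $z-\mu_m$ is a regular value of $q:\R^{2n}\to\R^2$. Therefore
\begin{equation}\label{eq:volume}
|\{\rho\in B':\mathsf d(\rho)\leq t'\}|\leq C_z\,t'^2\quad\text{for all }t'>0,
\end{equation}
and \eqref{eq:count} follows.

\item {\em Conclusion.} Let $t_j$ be the singular values of $F(z)$, and let $\eta\in(0,\frac12)$. Then
$$\cU(z)=\eps^n\sum_j\log\max(t_j,\eta)-\eps^n\int_0^\eta\mathsf n(t)\,\frac{dt}t .$$
Since $\mathsf n(t)=0$ for $t<c/\cN$, \eqref{eq:count} bounds the last term by $C_z\eta^2+C_z\eps\log(2+\cN)$. By \eqref{eq:szego}, the first term has a limit as $\eps\to0$. As $\eta\to0$, this limit decreases to $\cU_{\rm Weyl}(z)$, which is finite by \eqref{eq:volume} (with $B'\supset B$).\qed
\end{enumerate}

\section{Resolvent estimate for a random boundary}\label{sec:random}

\subsection{Reduction to finitely many parameters}
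Fix integers $A,R\geq2$. Let $\cF_A$ be the set of real functions $f$ on the unit ball of $\R^n$ with
$$f(0)=0,\qquad\nabla f(0)=0,\qquad\nabla^2f(0)\geq1/A,\qquad\|f\|_{C^3}\leq A.$$
We choose $\chi_0$, $C_0$ and $\ell$ once for all $f\in\cF_A$. All the estimates of this section are uniform in $f\in\cF_A$.

Let $\eta>0$ be small, and let $(s_l)$ be a finite $\eta/2$-dense subset of the shell $\{3\eta\leq|s|\leq\sqrt{2AR}\}$. Since $\gamma<1$, there is a real Gevrey function $\chi_1$, equal to $1$ on $\{|s|\leq1\}$ and supported in $\{|s|\leq2\}$, with $|\widehat{\chi_1}(\xi)|\leq Ce^{-|\xi|^\gamma}$. Let $(W_\alpha)_{\alpha\in\mathcal I}$ be the family of the functions
$$\chi_1\Big(\frac{s-s_l}\eta\Big)\cos(p\cdot s),\qquad\chi_1\Big(\frac{s-s_l}\eta\Big)\sin(p\cdot s),\qquad p\in\Z^n,\quad|p|\leq3\sqrt R/\eps .$$
There are $O(\eps^{-n})$ of them. They vanish on $\{|s|\leq\eta\}$, and $|W_\alpha|+|\eps\nabla W_\alpha|\leq C$.

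Given a shift $|s_0|\leq\eps$ and parameters $t=(t_\alpha)$, put $W_t=\sum t_\alpha W_\alpha(\cdot+s_0)$. Adding $\eps^2W_t(x'/\eps)$ to $f$ changes $P^f$ into the operator $P_t$ with coefficients $a+\eps\nabla W_t$ and $V+W_t$. We denote by $\mathbb P_t$ and $\mathbb E_t$ the uniform probability and the average over $t\in[-\delta,\delta]^{\mathcal I}$. For such $t$, the operator $P_t$ is admissible and satisfies \eqref{eq:local}.

\begin{proposition}\label{prop:cube}
For every $\eta_0>0$, there exist $\eta,C>0$ such that, for small $\eps$, all $f\in\cF_A$ and all $|s_0|\leq\eps$,
$$\mathbb P_t\Big(\big|\{z\in D(0,R):\cN_t(z)\geq\delta^{-2}\}\big|\geq\eta_0\Big)\leq C\delta^8 .$$
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:resolvent} using Proposition \ref{prop:cube}]~
\begin{enumerate}[1.]
\item Fix $\eta_0>0$ and $x_0\in\R^n$. Let $w_t$ be the $2\pi\Z^n$-periodization of $\eps^2\sum t_\alpha W_\alpha((x'-x_0)/\eps)$. For a term of frequency $p$, the Fourier coefficient of index $p'$ is at most $C\delta\max_\pm e^{-|\eta(\eps p'\pm p)|^\gamma}$. Moreover,
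$$|p'|^{1/\sigma}\leq(|p|/\eps)^{1/\sigma}+\eps^{-1/\sigma}|\eps p'\pm p|^{1/\sigma}\leq C\eps^{-2/\sigma}+|\eps p'\pm p|^{2/\sigma}.$$
We now use that $2/\sigma<\gamma$. Adding $w_t$ to $w$ amounts to translating the sequence $(\mathsf g_p,\mathsf g_p')$ by a vector of $\ell^2$ norm at most $\delta\eps^{-C}\exp(C\eps^{-2/\sigma})\leq1$. By the Cameron-Martin formula \cite[\S2.4]{Bog}, the density of the original law with respect to the translated one has second moment at most $e$. The Cauchy-Schwarz inequality gives, for every Borel set $\mathcal E$ of functions,
\begin{equation}\label{eq:CM}
\mathbb P(w\in\mathcal E)^2\leq e\,\mathbb P(w+w_t\in\mathcal E).
\end{equation}

\item Let $\mathcal E$ be the set of $w$ for which there is $x_*$ with $|x_*-x_0|\leq\eps^2$ such that $f=f_{w,x_*}$ belongs to $\cF_{A-1}$ and $P^f$ satisfies
\begin{equation}\label{eq:bad}
\big|\{z\in D(0,R):\cN(z)\geq\delta^{-2}\}\big|\geq\eta_0 .
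\end{equation}
Such a critical point $x_*$ is unique by convexity, and depends continuously on $w\in C^3$. Hence $\mathcal E$ is a Borel set. The function $w_t$ vanishes on $\{|x'-x_0|\leq\eta\eps\}$ and $\|w_t\|_{C^3}\leq1$. So if $w+w_t\in\mathcal E$ for some $t$, then the point $x_*$ does not depend on $t$, and $f_{w,x_*}\in\cF_A$. Proposition \ref{prop:cube}, with $s_0=(x_*-x_0)/\eps$, shows that $\mathbb P_t(w+w_t\in\mathcal E)\leq C\delta^8$ for every $w$. Averaging \eqref{eq:CM} in $t$, we get $\mathbb P(w\in\mathcal E)\leq C\delta^4$.

Now let $x_0$ run over an $\eps^2$-net of $\{|x'|\leq A\}$. For small $\eps$, the probability that \eqref{eq:bad} holds for some $|x_*|\leq A$ with $f_{w,x_*}\in\cF_{A-1}$ is at most $C\eps^{-2n}\delta^4\leq\delta^3$.

\item Define $\eps_{i+1}=\eps_i-\delta(\eps_i)^3$, starting from a small $\eps_1$. Then $\eps_i$ decreases to $0$ and $\sum\delta(\eps_i)^3<\infty$. By the Borel-Cantelli lemma, almost surely, the event of step 2 occurs for finitely many $\eps_i$ only.

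The coefficients of $P^f$ satisfy $|\partial_\eps a|\leq C/\eps$ and $|\partial_\eps V|\leq C|s|^2/\eps$. For $\eps\in[\eps_{i+1},\eps_i]$, the operators at $\eps$ and $\eps_i$ thus differ by $O(\delta(\eps_i)^3/\eps_i)$ as maps $\cV\to\cV'$. The two norms on $\cV$ agree up to a factor $1+o(1)$. Hence $\cN(z)<\delta(\eps_i)^{-2}$ at $\eps_i$ implies $\cN(z)\leq2\delta(\eps)^{-2}$ at $\eps$. We conclude by intersecting over all integers $A$, $R$ and $1/\eta_0$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The two key lemmas}
We put
\begin{align*}
D_\eta&:=\{z\in D(0,R):|\Im(z-\mu_m)|\geq\sqrt\eta\text{ for all }m\},\\
\cS(z)&:=\{s\in\R^n:Q(s)=\Im(z-\mu_m)\text{ for some }m\}.
\end{align*}
For small $\eta$ and $z\in D_\eta$, the set $\cS(z)$ is a finite union of ellipsoids contained in the shell $\{10\eta\leq|s|\leq\sqrt{2AR}\}$. Let $\mathcal I(z)$ be the set of $\alpha$ for which the support of $W_\alpha(\cdot+s_0)$ meets the $2\eta$-neighborhood of $\cS(z)$.

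\begin{lemma}[Locality]\label{lem:locality}
If $z\in D_\eta$, and $t,t'\in[-\delta,\delta]^{\mathcal I}$ agree on $\mathcal I(z)$, then
$$\cN_{t'}(z)^{-1}\leq2\,\cN_t(z)^{-1}+e^{-c/\eps}.$$
\end{lemma}

\begin{lemma}[Fractional moment]\label{lem:moment}
One has $\displaystyle\int_{D_\eta}\mathbb E_t\big[\cN_t(z)^{1/2}\big]\,dz\leq\eps^{-C}\delta^{-1/2}$, where $dz$ is the area measure.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cube} using Lemmas \ref{lem:locality} and \ref{lem:moment}]
Call a tuple $(z_1,\dots,z_{24})\in D_\eta^{24}$ {\em separated} if $|\Im(z_i-\mu_m)-\Im(z_j-\mu_{m'})|\geq\sqrt\eta$ whenever $i\neq j$ and $\Im\mu_m,\Im\mu_{m'}\leq R$. We choose $\eta$ so small that the other tuples of $D(0,R)^{24}$ have measure at most $\eta_0^{24}/2$. For a separated tuple and small $\eta$, the sets $\cS(z_i)$ are at mutual distances at least $10\eta$. The sets $\mathcal I(z_i)$ are then disjoint.

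Let $t^i$ be obtained from $t$ by setting to zero the coordinates outside $\mathcal I(z_i)$. Since $e^{-c/\eps}\leq\delta^2$, Lemma \ref{lem:locality} gives
$$\{\cN_t(z_i)\geq\delta^{-2}\}\subset\{\cN_{t^i}(z_i)\geq\delta^{-2}/3\}\subset\{\cN_t(z_i)\geq\delta^{-2}/7\},$$
and the $24$ events in the middle are independent. Let $\mathsf m(t)$ be the measure of the set of separated tuples with $\cN_t(z_i)\geq\delta^{-2}$ for all $i$. By Lemma \ref{lem:moment} and Markov's inequality,
$$\mathbb E_t[\mathsf m]\leq\Big(\int_{D_\eta}\mathbb P_t\big(\cN_t(z)\geq\delta^{-2}/7\big)\,dz\Big)^{24}\leq\big(3\eps^{-C}\delta^{1/2}\big)^{24}\leq\delta^8 .$$
On the event in the statement, $\mathsf m(t)\geq\eta_0^{24}/2$. We conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:locality}]~
\begin{enumerate}[1.]
\item We first show that $\|v\|_\cV\leq C\|(P_t-z)v\|_{\cV'}$ if $v$ vanishes on the $\eta$-neighborhood of $\cS(z)$. Take a partition of unity $\sum\theta_j(s)^2=1$ with bounded overlap, supports of diameter $O(\sqrt\eps)$, and $|\nabla_\eps\theta_j|\leq C\sqrt\eps$. If $\supp\theta_j$ does not meet $[-\ell,\ell]^n$, the estimate holds for $\theta_jv$ by \eqref{eq:coercive}.

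Otherwise, if $\theta_jv\neq0$, pick $s^j\in\supp\theta_j$ at distance at least $\eta$ from $\cS(z)$. As $z\in D_\eta$, we have $|\Im(z-\mu_m)-Q(s^j)|\geq c$ for all $m$. By \eqref{eq:local}, on $\supp\theta_j$ the coefficients of $P_t$ are those of $\sA-\eps^2\Delta+iQ(s^j)$, up to $O(\sqrt\eps)$. The estimate for $\theta_jv$ then follows from the Fourier transform in $s$ and Lemma \ref{lem:airy} (ii).

We sum the squares of these estimates. The commutators contribute $O(\eps)\|v\|_\cV^2$, and $\sum\|\theta_j\psi\|^2_{\cV'}\leq C\|\psi\|_{\cV'}^2$ by duality. This proves the claim.

\item Since $P_t-z$ has index $0$, $\cN_t^{-1}$ is the infimum of $\|(P_t-z)u\|_{\cV'}$ over $\|u\|_\cV=1$. Apply Lemma \ref{lem:agmon} with $\varrho=(\dist(s,\cS(z))-\eta)_+/\eps$ and $T=\eta/\eps$. (If $\cS(z)$ is empty, use step 1 directly.) The coefficients of $P_{t'}-P_t$ are $O(\eps^{-n}\delta)$ and supported in $\{\varrho\geq T\}$. Hence
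$$\|(P_{t'}-P_t)u\|_{\cV'}\leq C\eps^{-n}\delta\big(\|(P_t-z)u\|_{\cV'}+e^{-c/\eps}\|u\|_\cV\big),$$
and $C\eps^{-n}\delta\leq1$ for small $\eps$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Lemma \ref{lem:moment}}
The derivative of $P_t$ in the direction of a function $W(s)$ is the operator $B_W$ given by
\begin{equation}\label{eq:BW}
(B_Wu,v)=\int_\HH iWuv-\eps\nabla W\cdot\big(\partial_yu\,Zv+Zu\,\partial_yv\big).
\end{equation}
Write $B_\alpha=\partial_{t_\alpha}P_t$, and recall the finite rank operator $K$ from \eqref{eq:K}. The main point is that a large resolvent is always detected by a second variation of the boundary.

\begin{lemma}\label{lem:variation}
There is $c>0$ such that, for small $\eps$, if $t\in[-\delta,\delta]^{\mathcal I}$, $z\in D_\eta$ and $\eps^{-4n}\leq\cN_t(z)<\infty$, then
$$\max_{\alpha,\beta\in\mathcal I}|\tr(B_\alpha KB_\beta K)|\geq c\,\eps^{2n}\cN_t(z)^2 .$$
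\end{lemma}

We prove it in \S\ref{sec:blowup}, and first deduce Lemma \ref{lem:moment}.
\begin{enumerate}[1.]
\item From the definitions, $\partial_{t_\alpha}\log\det F=\tr(B_\alpha K)$ and
$$\partial_{t_\beta}K=-GB_\beta G+\tG B_\beta\tG=-KB_\beta K-\tG B_\beta K-KB_\beta\tG .$$
The operators $B_\alpha$ and $\partial_{t_\beta}B_\alpha$ are uniformly bounded from $\cV$ to $\cV'$, and $\rank K=O(\eps^{-n})$. Therefore
$$\partial_{t_\alpha}\partial_{t_\beta}\log\det F=-\tr(B_\alpha KB_\beta K)+O(\eps^{-n}\cN_t).$$
Let $\mathbf e$ run over the $O(\eps^{-2n})$ vectors $\mathbf e_\alpha\pm\mathbf e_\beta$, where $(\mathbf e_\alpha)$ is the canonical basis of $\R^{\mathcal I}$. By Lemma \ref{lem:variation} and polarization, outside the null set $\{\det F_t(z)=0\}$,
\begin{equation}\label{eq:pointwise}
\cN_t(z)^{1/2}\leq\eps^{-2n}+C\eps^{-n/2}\sum_{\mathbf e}\big|\partial_{\mathbf e}^2\log\det F_t(z)\big|^{1/4}.
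\end{equation}

\item Fix $\mathbf e$, $z$ and $t\in[-3\delta,3\delta]^{\mathcal I}$. The operator $P_{t+\tau\mathbf e}$ is admissible for complex $\tau$ in a fixed disk $D(0,c_1)$. So $\mathsf D(\tau)=\det F_{t+\tau\mathbf e}(z)$ is holomorphic on this disk, and $|\mathsf D(\tau)|\leq e^{\mathsf M}|\mathsf D(0)|$, where
$$\mathsf M=\mathsf M(t,z):=\eps^{-n}(C-\cU_t(z))\geq1 .$$
By Jensen's formula, $\mathsf D$ has $O(\mathsf M)$ zeros $\tau_j$ in $\{|\tau|\leq c_1/2\}$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit}, $\mathsf D'/\mathsf D-\sum(\tau-\tau_j)^{-1}=O(\mathsf M)$ on $\{|\tau|\leq c_1/4\}$. Thus $|(\log\mathsf D)''|\leq\sum|\tau-\tau_j|^{-2}+C\mathsf M$ on $[-\delta,\delta]$, and
\begin{equation}\label{eq:line}
\frac1{2\delta}\int_{-\delta}^\delta|(\log\mathsf D)''(\tau)|^{1/4}\,d\tau\leq C\,\mathsf M(t,z)\,\delta^{-1/2}.
\end{equation}

\item Consider the box obtained from the cube $[-\delta,\delta]^{\mathcal I}$ by tripling the sides $\alpha$ and $\beta$. Its volume is at most $9$ times that of the cube, and its translate by $\tau\mathbf e$ contains the cube whenever $|\tau|\leq\delta$. We average \eqref{eq:line} over $t$ in this box and integrate in $z$. By Proposition \ref{prop:F} (iv), $\int_{D(0,R)}\mathsf M(t,z)\,dz\leq C\eps^{-n}$, so
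$$\int_{D(0,R)}\mathbb E_t\Big[\big|\partial_{\mathbf e}^2\log\det F_t(z)\big|^{1/4}\Big]\,dz\leq C\eps^{-n}\delta^{-1/2}.$$
Together with \eqref{eq:pointwise}, this proves Lemma \ref{lem:moment}.\qed
\end{enumerate}

\subsection{Proof of Lemma \ref{lem:variation}}\label{sec:blowup}
Suppose that the lemma is false. Then, along a sequence $\eps\to0$, there are $f,s_0,t,z$ such that $P=P_t$ satisfies
\begin{equation}\label{eq:contradiction}
\eps^{-4n}\leq\cN<\infty,\qquad\max_{\alpha,\beta}|\tr(B_\alpha KB_\beta K)|=o(\eps^{2n}\cN^2).
\end{equation}
We pass to subsequences freely. In particular, $z\to z_\infty$ and $Q\to Q_\infty$. After a unitary dilation, we use the variable $X=s/\eps$, so that $\eps\nabla_s=\nabla_X$.

We identify $K$ with its kernel $K(X,y,X',y')\in\cV\otimes\cV$. Since $K=K^T$,
\begin{equation}\label{eq:trace}
\tr(B_WKB_{W'}K)=\big((B_W\otimes B_{W'})K,K\big).
\end{equation}
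Moreover, $(P-z)K=\Lambda\Pi\tG$ has rank $O(\eps^{-n})$ and is uniformly bounded from $\cV'$ to $L^2$. So the kernel solves
\begin{equation}\label{eq:kernel}
((P-z)\otimes1)K=O(\eps^{-n/2})\quad\text{in }L^2\otimes\cV,
\end{equation}
together with the symmetric equation in the second variable.

\begin{enumerate}[1.]
\item {\em Local bounds.} For $j\in\Z^n$, let $\cC_j=(j+[0,1]^n)\times(0,\infty)$. Let $\cV_j$ be the space of restrictions to this column, with norm $\|e(u)\|_{L^2(\cC_j)}$. Let $\theta_j(X)$ be the translates of a cutoff equal to $1$ on $[0,1]^n$. Applying admissibility to $\theta_ju$ and moving one factor $\theta_j$ across $P$, we obtain the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\|u\|_{\cV_j}\leq C\|u\|_{L^2(\supp\theta_j)}+C\|\theta_j(P-z)u\|_{\cV'}.
\end{equation}
It holds as well for functions with values in a Hilbert space. Put
$$\Gamma:=\max_{j,j'}\|K\|_{L^2(\cC_j\times\cC_{j'})}.$$
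We have $\|K\|_{L^2\otimes L^2}\geq c\cN$. By admissibility and \eqref{eq:kernel}, the norms of $K$ in $\cV\otimes L^2$ and $L^2\otimes\cV$ are at most $C\|K\|_{L^2\otimes L^2}$. So half of the $L^2$ mass of $K$ lies in $\{|s|,|s'|\leq C\}$, a region covered by $O(\eps^{-2n})$ products of columns. Therefore
\begin{equation}\label{eq:Gamma}
\Gamma\geq c\,\eps^n\cN\geq c\,\eps^{-3n}.
\end{equation}
We apply \eqref{eq:cacc} in the first variable, with values in $L^2(\cC_{j'})$, and then in the second, with values in $\cV_j$. By \eqref{eq:kernel}, this gives
\begin{equation}\label{eq:uniform}
\|K\|_{\cV_j\otimes\cV_{j'}}\leq C\Gamma\quad\text{for all }j,j'.
\end{equation}

\item {\em Blow-up.} Let $(j_*,j'_*)$ be a pair at which $\Gamma$ is attained. The norms in \eqref{eq:uniform} contain the weights $|s|$ and $|s'|$, so $\eps j_*$ and $\eps j'_*$ are bounded. Let $s_*$ and $s_*'$ be their limits, and put
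$$K_\eps:=\Gamma^{-1}K(X+j_*,y,X'+j'_*,y').$$
In the translated variables, $a\to0$ and $V\to Q_\infty(s_*)$ (respectively $Q_\infty(s'_*)$) locally uniformly, by \eqref{eq:local}. On each fixed column, the weight in $e(u)$ is comparable to $1+y$, and the embedding in $L^2$ is compact. Hence $K_\eps\to K_\infty$ on each product of columns, weakly in $\cV_j\otimes\cV_{j'}$ and strongly in $L^2$. The limit is non-zero, its norms on products of columns are uniformly bounded, and by \eqref{eq:kernel} and \eqref{eq:Gamma},
\begin{equation}\label{eq:limit}
(\sA_y-\Delta_X-\zeta)K_\infty=0=(\sA_{y'}-\Delta_{X'}-\zeta')K_\infty,
\end{equation}
where $\zeta=z_\infty-iQ_\infty(s_*)$ and $\zeta'=z_\infty-iQ_\infty(s'_*)$.

By \eqref{eq:kernel}, \eqref{eq:limit} and the convergence of the coefficients, $\theta_j(P-z)(K_\eps-K_\infty)\to0$ in $\cV'\otimes\cV_{j'}$, and likewise in the second variable. Applying \eqref{eq:cacc} twice to $K_\eps-K_\infty$, as in step 1, we find that the convergence is strong in each $\cV_j\otimes\cV_{j'}$.

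\item {\em Structure of the limit.} The $\mu_m$ have distinct imaginary parts, so at most one $m$ satisfies $\zeta-\mu_m\in[0,\infty)$. Let $\varpi=(\cdot,u_m)u_m$ for this $m$, and $\varpi=0$ if there is none. Then $(\sA+|\xi|^2-\zeta)^{-1}(1-\varpi)$ extends smoothly to all $\xi\in\R^n$. Given $\psi(X,y)$ with $\widehat\psi\in C_c^\infty(\R^n;L^2(0,\infty))$, we test the first equation in \eqref{eq:limit} against the Schwartz function with Fourier transform $(\sA+|\xi|^2-\zeta)^{-1}(1-\varpi)\widehat\psi(\xi)$. This gives $(1-\varpi)K_\infty=0$. The same argument applies in the second variable.

Since $K_\infty\neq0$, there exist $m,m'$ with $\zeta-\mu_m,\ \zeta'-\mu_{m'}\in[0,R]$, and
$$K_\infty=\mathsf k(X,X')\,u_m(y)\,u_{m'}(y'),\qquad\mathsf k\neq0 .$$
By \eqref{eq:limit}, $\widehat{\mathsf k}$ is supported in $\{|\xi|,|\xi'|\leq\sqrt R\}$. Being uniformly locally in $L^2$, the function $\mathsf k$ is therefore smooth and bounded, with bounded derivatives. We also obtain $Q_\infty(s_*)=\Im(z_\infty-\mu_m)\in[\sqrt\eta,R]$. So $s_*$ lies within $\eta/2$ of one of the centers $s_l$, and the same is true of $s'_*$.

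\item {\em Test functions.} Let $\widehat{W_\infty}\in C_c^\infty(\{|\xi|<3\sqrt R\})$. By the Poisson summation formula,
\begin{align*}
W(s)&:=\chi_1\Big(\frac{s+s_0-s_l}\eta\Big)\sum_{p\in\Z^n}W_\infty\Big(\frac{s+2\pi p}\eps-j_*\Big)\\
&\phantom{:}=\chi_1\Big(\frac{s+s_0-s_l}\eta\Big)\Big(\frac\eps{2\pi}\Big)^n\sum_{p\in\Z^n}\widehat{W_\infty}(\eps p)\,e^{ip\cdot(s-\eps j_*)} .
\end{align*}
This is a complex linear combination of the $W_\alpha(\cdot+s_0)$, with coefficients bounded in $\ell^1$. In the translated variable, $W\to W_\infty$ in $C^1_{\rm loc}$, and $|W|+|\nabla_XW|\leq C(1+|X|)^{-n-1}$. We construct $W'$ near $s'_*$ in the same way, from a second function $W'_\infty$.

By \eqref{eq:contradiction} and \eqref{eq:Gamma}, $\Gamma^{-2}\tr(B_WKB_{W'}K)\to0$. On the other hand, we can pass to the limit in \eqref{eq:trace}. The strong convergence of step 2 handles each product of columns, and \eqref{eq:uniform} with the decay of $W$ and $W'$ dominates the sum. In \eqref{eq:BW}, we use $\int u_m^2=1$ and $\int u_mu_m'=-\frac12u_m(0)^2$, and integrate by parts in $X$. We do the same in $X'$, and find
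\begin{equation}\label{eq:zero}
\iint\big(\mathsf b_m(D)W_\infty\big)(X)\,\big(\mathsf b_{m'}(D)W'_\infty\big)(X')\,\mathsf k(X,X')^2\,dX\,dX'=0,
\end{equation}
where $\mathsf b_m(D)$ is the Fourier multiplier with symbol $\mathsf b_m(\xi)=i+\frac12u_m(0)^2|\xi|^2$.

\item {\em Conclusion.} By Lemma \ref{lem:airy} (i), $\mathsf b_m=i$ in the Dirichlet case and $\mathsf b_m=i(1+|\xi|^2/(2\mu_m))$ in the Neumann case. Since $\mu_m$ is not real, $\mathsf b_m$ never vanishes. So \eqref{eq:zero} says that the Fourier transform of $\mathsf k^2$ vanishes on $\{|\xi|,|\xi'|<3\sqrt R\}$. By step 3, it is supported in $\{|\xi|,|\xi'|\leq2\sqrt R\}$. Hence $\mathsf k^2=0$, which contradicts $\mathsf k\neq0$.\qed
\end{enumerate}

\appendix
\section{Airy and Hermite functions}\label{app}

The operator $\sA$ has compact resolvent, and its eigenvalues are the $\mu_m$. The corresponding eigenspaces are spanned by $\Ai(e^{i\pi/6}y-|\mu_m|)$; see \cite{GHH}.

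\begin{lemma}\label{lem:airy}~
\begin{itemize}
\item[(i)] Each $\mu_m$ is algebraically simple, and has an eigenfunction with $\int u_m^2=1$. In the Neumann case, $u_m(0)^2=i/\mu_m$.
\item[(ii)] Let $|z|\leq2R$ and $\Re\beta,\Im\beta\geq0$. Put $\|v\|_\beta^2=\|v\|_\cY^2+|\beta|\|v\|^2$, and let $\|\cdot\|_\beta'$ be the dual norm. Then
$$\min\{1,\dist(z-\beta,\spec\sA)\}\,\|v\|_\beta\leq C_R\,\|(\sA+\beta-z)v\|'_\beta .$$
\end{itemize}
\end{lemma}
\begin{proof}
Multiplying $\sA u=\mu_mu$ by $2u'$ and integrating gives $i\int u^2=u'(0)^2+\mu_mu(0)^2$. Exactly one term on the right vanishes, so $\int u^2\neq0$. As $\sA^T=\sA$, the function $u$ is not in the range of $\sA-\mu_m$. This proves (i).

For large $|\beta|$, (ii) follows from
$$\Re\big[e^{-i\pi/4}((\sA+\beta-z)v,\bar v)\big]\geq2^{-1/2}\|v\|_\beta^2-(1+2R)\|v\|^2 .$$
For bounded $\beta$, it holds because the resolvent $\cY'\to\cY$ is meromorphic with simple poles.
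\end{proof}

\begin{lemma}\label{lem:hermite}
Each of the operators $s_l$ and $\eps\partial_{s_l}$ maps $\phi_j$ to a linear combination of the (at most two) functions $\phi_{j'}$ whose index differs from $j$ by $\pm1$ in position $l$. The coefficients are bounded by $C\min(\beta_j,\beta_{j'})^{1/2}$. Moreover, for $\eta\in(0,1)$,
$$\big\|e^{(1-\eta)\Phi/\eps}\big(|\phi_j|+|s\phi_j|+|\eps\nabla\phi_j|\big)\big\|\leq C_\eta^{|j|+1}.$$
\end{lemma}
\begin{proof}
The first claim follows from the recurrence relations
$$\sqrt2\,X\mathsf h_d=\sqrt d\,\mathsf h_{d-1}+\sqrt{d+1}\,\mathsf h_{d+1},\qquad\sqrt2\,\mathsf h_d'=\sqrt d\,\mathsf h_{d-1}-\sqrt{d+1}\,\mathsf h_{d+1}.$$
It reduces the second claim to the estimate of $\phi_j$ itself. Apply Cauchy's inequality on $|\tau|=\sqrt d$ to the generating function $e^{2X\tau-\tau^2}$ of the Hermite polynomials $H_d$. For $X\in\mathbb C$ and $\eta'>0$, this gives
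$$\frac{|H_d(X)|}{\sqrt{2^dd!}}\leq e^{d+2|X|\sqrt d}\leq e^{(1+1/\eta')d+\eta'|X|^2}.$$
The Gaussian factor of $\phi_j$ has modulus $e^{-\Phi/\eps}$, so it suffices to take $\eta'=\eta/4$ and to integrate.
\end{proof}

\end{document}
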